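\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\one}{\mathbf 1}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Decay outside an oscillating obstacle]{Decay of local energy for the Schr\"odinger equation outside an oscillating obstacle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Schr\"odinger equation in dimension $d\geq3$ outside a smooth obstacle which undergoes a periodic translation, for instance a harmonic oscillation of any amplitude and frequency. With no assumption on trapped rays, we prove a limiting absorption principle with exponential loss for the Floquet operator. It follows that the spectrum is purely absolutely continuous and that the local energy, averaged in time and measured with a loss of derivatives, decays logarithmically. This rate is optimal. For non-trapping or weakly trapping obstacles, every solution scatters.
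\end{abstract}
\maketitle

\section{Introduction}

For an obstacle at rest, local energy decays whatever the geometry, and trapped rays only affect the rate. Burq \cite{B} proved that the cut-off resolvent outside any smooth obstacle grows at most like $e^{C\sqrt E}$ at energy $E$, and deduced logarithmic decay for the wave equation. For the Schr\"odinger equation, the non-trapping case goes back to Tsutsumi \cite{Ts}, and the general case is treated in \cite{BD}.

Let $\Theta\subset\R^d$ be a compact set with $C^\infty$ boundary and connected complement $\Omega$, and let $P=-\Delta$ be the Dirichlet Laplacian on $\Omega$.

\begin{theo}[Burq--Ducomet]\label{tBD}
If $\chi\in C_0^\infty(\R^d)$ and $k\geq 2$ is an even integer, then
\[
\|\chi e^{-itP}(1-iP)^{-k}\chi\|_{L^2\to L^2}\leq C(\log t)^{-2k},\qquad t\geq2 .
\]
\end{theo}

Much less is known when the obstacle moves. For the wave equation we refer to Cooper and Strauss \cite{CS} and to Petkov's book \cite{Pe}. In that case the local energy can grow exponentially \cite{PR}. Here we study
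\begin{equation}\label{schrod}
\begin{cases}
(i\partial_t+\Delta)u=0&\text{in }\Omega+c(t),\\
u=0&\text{on }\partial\Omega+c(t),\\
u|_{t=0}=u_0\in L^2(\Omega),
\end{cases}
\end{equation}
where $c$ is periodic and $c(0)=0$. The $L^2$ norm is conserved but the kinetic energy is not, and the first question is whether the motion can hold a particle near the obstacle for all time. Rellich's uniqueness theorem does not answer it. A solution which is periodic up to a phase has infinitely many harmonics of negative energy, and these can be square integrable without vanishing near infinity.

In the frame of the obstacle, \eqref{schrod} describes a hard core in a uniform alternating electric field. The question is therefore the ionization problem for the AC Stark effect, with an obstacle in place of a potential. For potentials, weak fields were studied by complex scaling in \cite{Y2,GY}, and a general spectral theory is developed in \cite{MS}. See also \cite{CLT} for spatially localized forcing and \cite{EKS} for rotating potentials. For uniform fields of arbitrary strength, the closest result we know is the following one \cite{CLS}.

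\begin{theo}[Costin--Lebowitz--Stucchio]
Let $\mathcal E$ be a nonzero real trigonometric polynomial of mean zero. Every $L^2(\R)$ solution of
$i\partial_tu=(-\partial_x^2-2\delta(x)+\mathcal E(t)x)u$
tends to zero in $L^2_{\rm loc}$ as $t\to\infty$.
\end{theo}

We prove that \eqref{schrod} has no bound states, for any obstacle in dimension $d\geq3$ and for a class of motions which contains all nonconstant trigonometric polynomials. We also extend Burq's resolvent estimate and a time-averaged form of Theorem \ref{tBD} to this setting. To our knowledge, neither the absence of bound states nor a decay rate was known for an oscillating obstacle of general shape. Trapping makes the problem non-perturbative at high energy as well: the drive couples infinitely many harmonics, whose unperturbed cut-off resolvents may be exponentially large.

We use the following ideas from earlier work. The combination of a Carleman estimate with a bound by the outgoing flux, after separating large angular momenta, is that of \cite{B}. The splitting at energy $(\log t)^2$, which turns resolvent bounds into decay, comes from \cite{B,BD}. Excluding a Floquet state by continuing it to complex times and applying a Phragm\'en--Lindel\"of theorem is the method of \cite{CLS}, where it rests on explicit matching at one point. Here the continuation is supplied by the Carleman estimate, and the Phragm\'en--Lindel\"of argument takes place in a complex momentum variable.

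\section{Assumptions and results}

Throughout, $d\geq3$, $B_R=\{|x|<R\}$ and $\Omega_R=\Omega\cap B_R$, where $R$ is large enough that $\Theta\subset B_R$. By scaling, we may take the period of $c:\R\to\R^d$ to be $2\pi$. We assume:
\begin{itemize}
\item[(A)] For some $\tau_*\in(0,+\infty]$, the function $c$ extends holomorphically to the strip $|\Ima t|<\tau_*$, and it is unbounded on this strip.
\end{itemize}
By Liouville's theorem, (A) holds for every nonconstant entire $c$, such as $c(t)=\alpha\sin t+\beta(1-\cos t)$ with $\alpha,\beta\in\R^d$ not both zero. It also holds when $c$ is meromorphic with a pole, as are the elliptic functions describing anharmonic oscillations.

The function $u(t,y+c(t))$ solves a Schr\"odinger equation on the fixed domain $\Omega$, with Hamiltonian
\[
H(t)=P+i\dot c(t)\cdot\nabla ,
\]
which is self-adjoint on $D(P)=H^2\cap H^1_0(\Omega)$. Let $U(t,s)$ be its unitary propagator and let $U(t)=U(t,0)$. The monodromy operator is $U(2\pi)$.

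Let $\T=\R/2\pi\Z$, with the measure $dt/2\pi$, and let $\cH=L^2(\T;L^2(\Omega))$. Following Howland \cite{Ho} and Yajima \cite{Y1}, we define the self-adjoint Floquet operator $K=-i\partial_t+H(t)$ on $\cH$ by
\begin{equation}\label{howland}
(e^{-i\sigma K}\phi)(t)=U(t,t-\sigma)\phi(t-\sigma).
\end{equation}
Conjugation by $e^{ikt}$, $k\in\Z$, shifts $K$ by an integer, and $e^{-2\pi iK}$ is unitarily equivalent to $\mathrm{Id}\otimes U(2\pi)$. We expand periodic functions as $w=\sum_n w_ne^{-int}$ and call $w_n$ the $n$-th harmonic. Let $M_a$ be the operator which multiplies the $n$-th harmonic by $e^{-a\sqrt{n_+}}$, where $n_+=\max(n,0)$.

Our first result is the time-periodic version of Burq's resolvent estimate.

\begin{theo}\label{tres}
Assume {\rm(A)}. For every $R$ there are $a,C>0$ such that
\[
\|M_a\one_{\Omega_R}(K-z)^{-1}\one_{\Omega_R}M_a\|_{\cH\to\cH}\leq C
\qquad\text{for } |\Rea z|\leq1,\ 0<\Ima z\leq1 .
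\]
\end{theo}

No quasi-energy is excluded, not even the thresholds $z\in\Z$. In the next statement, $H^{-s}(\Omega_R)$ is the space of restrictions of elements of $H^{-s}(\R^d)$.

\begin{theo}\label{tdec}
Assume {\rm(A)}. Then $U(2\pi)$ has purely absolutely continuous spectrum. For all $s>0$, all $R$ and all $u_0\in L^2(\Omega)$, we have $U(t)u_0\to0$ in $H^{-s}(\Omega_R)$ as $t\to\pm\infty$. Moreover,
\begin{equation}\label{log}
\Big(\frac1T\int_0^T\|U(t)u_0\|^2_{H^{-s}(\Omega_R)}\,dt\Big)^{1/2}\leq\frac{C_{s,R}}{(\log T)^s}\|u_0\|_{L^2},\qquad T\geq2 .
\end{equation}
\end{theo}

As in Theorem \ref{tBD}, each derivative lost gives one power of the logarithm. This cannot be improved. An example is a spherical shell with a small hole, oscillating along the axis through the hole.

\begin{theo}\label{topt}
Assume {\rm(A)} and that the first two components of $c$ vanish. Put $\varrho=(y_1^2+y_2^2)^{1/2}$, and suppose that $B_1\subset\Omega$ and $\{|y|=1,\ \varrho>1/10\}\subset\partial\Omega$. Then for every $s>0$ there is $\kappa>0$ such that, for every large $T$, the left side of \eqref{log} is at least $\kappa(\log T)^{-s}$ for some $u_0$ of norm one.
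\end{theo}

Our last result has no loss of derivatives. It requires a hypothesis on the obstacle at rest:
\begin{itemize}
\item[(W)] For every $\chi\in C_0^\infty(\R^d)$, $\sup_{0<\varepsilon\leq1}\|\chi(P-E-i\varepsilon)^{-1}\chi\|\to0$ as $E\to+\infty$.
\end{itemize}

\begin{theo}\label{tweak}
Assume {\rm(A)} and {\rm(W)}. For every $R$,
\begin{equation}\label{ile}
\int_\R\|U(t)u_0\|_{L^2(\Omega_R)}^2\,dt\leq C_R\|u_0\|^2_{L^2}.
\end{equation}
For every solution $u$ of \eqref{schrod}, extended by zero, there are $u_\pm\in L^2(\R^d)$ with
\[
\lim_{t\to\pm\infty}\|u(t)-e^{it\Delta}u_\pm\|_{L^2(\R^d)}=0 .
\]
The maps $u_0\mapsto u_\pm$ are unitary from $L^2(\Omega)$ onto $L^2(\R^d)$.
\end{theo}

\begin{rem}
The norm in (W) is $O(E^{-1/2})$ for non-trapping obstacles \cite{BGT}. It is $O(E^{-1/2}\log E)$ for unions of strictly convex bodies satisfying Ikawa's conditions \cite{B2}.
\end{rem}

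\begin{rem}
Without (W), we do not know whether every solution tends to zero in $L^2_{\rm loc}$. Theorem \ref{tdec} shows that mass can remain near the obstacle only by moving to ever higher frequencies. We also do not treat $d=2$, or motions outside the class (A).
\end{rem}

\section{Transfer estimates: from the fixed frame to the moving frame}\label{s3}

In this section we bound the harmonics of a solution near the obstacle by the flux which it radiates. Fix $R$ with $\Theta\subset B_{R-1}$. Let $|\Rea z|\leq1$ and $0<\Ima z\leq1$, let $f\in\cH$ be supported in $|y|\leq R-1$, and put
\begin{equation}\label{flux}
w=(K-z)^{-1}f,\qquad F^2=\Ima z\,\|w\|^2=|\Ima\langle f,w\rangle| .
\end{equation}
Constants are independent of $z$, $f$ and the index of the harmonic, unless stated otherwise.

Write $\dot c=\sum b_je^{-ijt}$. By (A), $|b_j|\leq C_\tau e^{-\tau|j|}$ for all $\tau<\tau_*$. Testing the equation for $w$ against $e^{-int}\phi$, $\phi\in D(P)$, gives
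\[
|\langle w_n,(P+1)\phi\rangle|\leq C\langle n\rangle(\|w\|+\|f\|)\|\phi\|_{H^1}.
\]
Hence $w_n\in H_0^1(\Omega)$, with norm $O(\langle n\rangle)$ for fixed $z$ and $f$. It follows that $w_n\in D(P)$ and
\begin{equation}\label{harm}
(P-n-z)w_n+i\sum_jb_j\cdot\nabla w_{n-j}=f_n .
\end{equation}

Choose $\theta\in C_0^\infty(B_R;[0,1])$ equal to $1$ near $\overline B_{R-1}$, and return to the fixed frame by setting
\begin{equation}\label{source}
\begin{gathered}
v(t,x)=((1-\theta)w)(t,x-c(t)),\qquad G(t,x)=g(t,x-c(t)),\\
g=[\Delta,\theta]w-i(\dot c\cdot\nabla\theta)w .
\end{gathered}
\end{equation}
Then $(-i\partial_t-\Delta-z)v=G$ on $\T\times\R^d$, so that
\[
v_m=R_0(m+z)G_m,\qquad R_0(\zeta)=(-\Delta-\zeta)^{-1}.
\]
The numbers $F_m=(\Ima z)^{1/2}\|v_m\|_{L^2(\R^d)}$ satisfy $\sum F_m^2\leq F^2$.

We recall the classical properties of the free resolvent for $d\geq3$ (see for instance \cite{Ya}). For $\chi\in C_0^\infty$, the operator $\chi R_0(\zeta)\chi$ extends continuously to $\Ima\zeta\geq0$. Its norm is $O(\langle\zeta\rangle^{-1/2})$ on $L^2$ and $O(1)$ from $H^{-1}$ to $L^2$. For each such $\zeta$, $R_0(\zeta)$ is convolution with an even fundamental solution of $-\Delta-\zeta$.

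\subsection{Changing frame}

\begin{lem}\label{lanal}
For $0<\tau<\tau_*$ there are $\rho(\tau)>\max_\R|c|$ and $C$ with the following property. If $(\Delta+m+z)h=0$ in the ball $B(y,\rho(\tau))$ and $|\alpha|\leq1$, then $t\mapsto\partial^\alpha h(y+c(t))$ extends holomorphically near $|\Ima t|\leq\tau$, and there
\[
|\partial^\alpha h(y+c(t))|\leq Ce^{\rho(\tau)\sqrt{m_+}}\|h\|_{L^2(B(y,\rho(\tau)))} .
\]
Its $j$-th harmonic obeys the same bound with the extra factor $e^{-\tau|j|}$.
\end{lem}

\begin{proof}
Let $k^2=m+z$, so that $|\Rea k|^2\leq m_++2$. The function $h(x)\cosh(kx_{d+1})$ is harmonic in a ball of radius $\rho=\rho(\tau)$ in $\R^{d+1}$, with $L^2$ norm at most $Ce^{\rho\sqrt{m_+}}\|h\|_{L^2}$. By the interior derivative estimates, it extends holomorphically to the concentric complex ball of radius $c_d\rho$, where $c_d>0$ depends only on $d$. There, it and its gradient are bounded by a multiple of this norm. Choose $\rho$ so large that $c_d\rho>\sup_{|\Ima t|\leq\tau}|c(t)|$. The last assertion follows by shifting the contour of integration.
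\end{proof}

We fix $\tau_0\in(0,\tau_*)$ once and for all, and put
\[
A_0=\rho(\tau_0),\qquad\rho_0=R+A_0,\qquad W_m=\sum_ne^{-\tau_0|m-n|}\|w_n\|_{L^2(\Omega_R)} .
\]
Each $G_m$ is supported in $B_{\rho_0}$.

\begin{lem}\label{lout}
For every bounded open set $\cA\subset\{|x|>\rho_0\}$,
\[
\|v_m\|_{L^2(\cA)}\leq C_\cA\langle m\rangle^{-1/2}e^{A_0\sqrt{m_+}}\,W_m .
\]
\end{lem}

\begin{proof}
For smooth $h$, put
\[
(\cL h)(t,y)=-2\nabla\theta(y)\cdot\nabla h(y+c(t))-\big(\Delta\theta(y)+i\dot c(t)\cdot\nabla\theta(y)\big)h(y+c(t)).
\]
With the bilinear pairing of distributions, \eqref{source} gives
\begin{equation}\label{pair}
\langle G_m,h\rangle=\int_\T e^{imt}\int w\,\cL h\,dy=\sum_n\int w_n\,(\cL h)_{m-n}\,dy .
\end{equation}
Let $\phi\in L^2(\cA)$ and $h=R_0(m+z)\phi$. Then $\int v_m\phi=\langle G_m,h\rangle$. In $B_{\rho_0}$ we have $(\Delta+m+z)h=0$ and $\|h\|_{L^2(B_{\rho_0})}\leq C_\cA\langle m\rangle^{-1/2}\|\phi\|$. By Lemma \ref{lanal},
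\begin{equation}\label{Lh}
|(\cL h)_j(y)|\leq C_\cA\langle m\rangle^{-1/2}e^{-\tau_0|j|+A_0\sqrt{m_+}}\|\phi\| .
\end{equation}
Inserting this in \eqref{pair} proves the lemma.
\end{proof}

\subsection{Estimating the open channels by the flux}

The next lemma is a form of the exterior estimate of \cite{B}. We prove it with a radial energy of the kind used in \cite{CV,Da}. Let $\cA_0=\{\rho_0<|x|<\rho_0+1\}$ and $r_1=\rho_0+2$.

\begin{lem}\label{lflux}
Let $\cA=\{\rho_1<|x|<\rho_2\}$ with $\rho_1\geq r_1$. Let $B\geq1$ and $L=r_1\sqrt{1+B^2}$. There are $A,C,C'\geq0$ such that
\[
\|u\|_{L^2(\cA)}\leq Ce^{A\sqrt E}E^{-1/4}\varepsilon^{1/2}\|u\|_{L^2(|x|>\rho_0)}+C'e^{-B\sqrt E}\|u\|_{L^2(\cA_0)}
\]
whenever $E\geq1$, $0<\varepsilon\leq1$, and $u\in H^1(|x|>\rho_0)$ solves $(\Delta+E+i\varepsilon)u=0$. The constant $C'$ is independent of $B$. If $\rho_1\geq2L$, one can take $A=0$.
\end{lem}

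\begin{proof}
By orthogonality we may assume $u=r^{-(d-1)/2}p(r)Y$, where $Y$ is a normalized spherical harmonic. Then $p,p'\in L^2(\rho_0,\infty)$ and
\[
p''+(E+i\varepsilon-\mu r^{-2})p=0,\qquad\mu\geq0 .
\]
Multiplying by $\bar p$ times the square of a cut-off and taking real parts gives $\|p'\|_{L^2(r_1,\infty)}\leq C\sqrt E\|p\|_{L^2}$. Therefore
\[
\delta:=2\varepsilon\int_{r_1}^\infty|p||p'|\,dr\leq C\sqrt E\,\varepsilon\|p\|_{L^2}^2 .
\]
The function $\Phi=|p'|^2+(E-\mu r^{-2})|p|^2$ is integrable, and $\Phi'\geq2\mu r^{-3}|p|^2-2\varepsilon|p||p'|$. Hence
\begin{equation}\label{energy}
\Phi(r)+2\mu\int_r^\infty s^{-3}|p(s)|^2\,ds\leq\delta,\qquad r\geq r_1 .
\end{equation}

Suppose first that $\mu\leq L^2E$. For $r\geq2L$, \eqref{energy} gives $|p'|^2+\frac34E|p|^2\leq\delta$. By Gronwall's lemma the same bound holds on $[r_1,2L]$ with an extra factor $e^{2A\sqrt E}$. This yields the first term of the estimate.

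Suppose now that $\mu>L^2E=r_1^2(E+\kappa^2)$, where $\kappa=B\sqrt E$. The function $\eta=|p|$ satisfies $\eta''\geq(\mu r^{-2}-E)\eta$ in the sense of distributions. It is thus convex up to the turning point $r_*=\sqrt{\mu/E}>r_1$. At that point \eqref{energy} gives $|p'(r_*)|\leq\sqrt\delta$, so $\eta'\leq\sqrt\delta$ on $(\rho_0,r_*)$.

On $(\rho_0,r_1)$ we have $\eta''\geq\kappa^2\eta$. For $r_0\in(\rho_0,\rho_0+1)$, integration against $\sinh\kappa(r-r_0)$ over $(r_0,r_1)$ gives
\[
\eta(r_1)\leq\frac{\eta(r_0)}{\cosh\kappa(r_1-r_0)}+\frac{\sqrt\delta}\kappa\leq2e^{-\kappa}\eta(r_0)+\sqrt{\delta/E}.
\]
Finally, \eqref{energy} at $r=r_1$ gives
\[
2\mu\rho_2^{-3}\int_{\rho_1}^{\rho_2}|p|^2\,dr\leq\delta+\mu\,\eta(r_1)^2 .
\]
Divide by $\mu\geq E$, insert the bound for $\eta(r_1)$, and average over $r_0$. The constants in this case do not depend on $B$.
\end{proof}

\subsection{Propagation to the obstacle}

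We need a global Carleman estimate of Fursikov--Imanuvilov type \cite{FI}. We include the proof because uniformity in $E$ is essential.

\begin{lem}\label{lcarl}
Let $\cO$ be a smooth bounded connected open set, and let $\Sigma\subset\cO$ be open and nonempty. There are $\varphi\in C^\infty(\overline\cO)$ with $\varphi\geq1$, and $s_0,C\geq1$, such that
\[
s^{3/2}\|e^{s\varphi}q\|+s^{1/2}\|e^{s\varphi}\nabla q\|\leq C\|e^{s\varphi}(\Delta+E)q\|+Cs^{3/2}\|e^{s\varphi}q\|_{L^2(\Sigma)}
\]
for all $s\geq s_0$, all $E\in(-\infty,s^2]$ and all $q\in H^2\cap H_0^1(\cO)$.
\end{lem}

\begin{proof}
By \cite[Lemma 1.1]{FI} (see also \cite[Lemma 2.68]{Co}), there is a smooth function $\psi$, positive in $\cO$ and zero on $\partial\cO$, with $\nabla\psi\neq0$ on $\overline\cO\setminus\Sigma$. Let $\varphi=e^{\beta\psi}$ with $\beta\geq1$, and let $p=e^{s\varphi}q$. Then $e^{s\varphi}(\Delta+E)q=Sp+S'p$, where
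\[
S=\Delta+s^2|\nabla\varphi|^2+E,\qquad S'=-s(2\nabla\varphi\cdot\nabla+\Delta\varphi).
\]
Integration by parts gives
\begin{multline*}
2\Rea\langle Sp,S'p\rangle=4s\int\varphi''(\nabla p,\nabla\bar p)+4s^3\int\varphi''(\nabla\varphi,\nabla\varphi)|p|^2\\
-s\int\Delta^2\varphi\,|p|^2-2s\int_{\partial\cO}\partial_\nu\varphi\,|\partial_\nu p|^2 .
\end{multline*}
The last term is nonnegative, because $\partial_\nu\varphi\leq0$. Let $C_0$ denote constants depending only on $\psi$. We have $\varphi''\geq-C_0\beta\varphi$ and $\varphi''(\nabla\varphi,\nabla\varphi)\geq\beta^3\varphi^3(\beta|\nabla\psi|^4-C_0)$. Pairing $Sp$ with $\varphi p$ and using $E\leq s^2$, we also get
\[
\int\varphi|\nabla p|^2\leq C_0s^2\beta^2\int\varphi^3|p|^2+C_\beta\big(\|Sp\|\|p\|+\|p\|^2\big).
\]
Since $\|Sp+S'p\|^2\geq\|Sp\|^2+2\Rea\langle Sp,S'p\rangle$, it follows that
\[
\|Sp+S'p\|^2\geq s\beta\int\varphi|\nabla p|^2+s^3\beta^3\int\varphi^3(4\beta|\nabla\psi|^4-C_0)|p|^2-C_\beta s^2\|p\|^2 .
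\]
Fix $\beta$ with $4\beta|\nabla\psi|^4\geq C_0+1$ outside $\Sigma$, and then take $s_0$ large.
\end{proof}

The next estimate holds for every $\tau<\tau_*$, however large $\dot c$ is on the line $\Ima t=\tau$.

\begin{prop}\label{pin}
For every $\tau\in(0,\tau_*)$ there are an annulus $\cA=\{r_1<|x|<\rho_2\}$ and constants $A,C$ such that, for all $k\in\Z$,
\begin{equation}\label{inward}
\|w_k\|_{H^1(\Omega_R)}\leq C\sum_me^{-\tau|k-m|+A\sqrt{m_+}}\big(\|f_m\|+\|v_m\|_{L^2(\cA)}\big).
\end{equation}
\end{prop}

\begin{proof}
Take $\tau'\in(\tau,\tau_*)$. Put $r=r_1+\rho(\tau')$, $\Sigma=\{r<|y|<r+1\}$ and $\rho_2=r+1+\rho(\tau')$. On $\Sigma$ we have $w(t,y)=\sum_mv_m(y+c(t))e^{-imt}$, so Lemma \ref{lanal} gives
\begin{equation}\label{shell}
\|w_n\|_{H^1(\Sigma)}\leq C\sum_me^{-\tau'|n-m|+\rho(\tau')\sqrt{m_+}}\|v_m\|_{L^2(\cA)} .
\end{equation}

Let $\chi\in C_0^\infty(B_{r+1})$ be equal to $1$ near $\overline B_r$, and let $q_n=\chi w_n$. By \eqref{harm},
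\[
(\Delta+n)q_n=-zq_n+i\sum_jb_j\cdot\nabla q_{n-j}-f_n+[\Delta,\chi]w_n-i\sum_j(b_j\cdot\nabla\chi)w_{n-j}.
\]
For each $n\in\Z$, apply Lemma \ref{lcarl} in $\cO=\Omega_{r+1}$ with $E=n$ and $s=s_n=\sqrt{\max(n,N)}$, where $N\geq s_0^2$ is to be chosen. Let $X_n$ be the left side of that estimate for $q=q_n$. Since $|s_n-s_{n-j}|\leq|j|/\sqrt N$,
\[
\|e^{s_n\varphi}\nabla q_{n-j}\|\leq N^{-1/4}e^{|j|\max\varphi/\sqrt N}X_{n-j},\qquad\|e^{s_n\varphi}q_n\|\leq N^{-3/4}X_n .
\]
As $|b_j|\leq Ce^{-\tau'|j|}$, we can fix $N$ so large that
\[
X_n\leq\sum_j\delta_jX_{n-j}+Y_n,\qquad \delta_j\geq0,\qquad\sum_j\delta_je^{\tau|j|}\leq\frac12,
\]
where
\[
Y_n=Ce^{C\sqrt{n_+}}\Big(\|f_n\|+\sum_je^{-\tau'|j|}\|w_{n-j}\|_{H^1(\Sigma)}\Big).
\]
The sequence $X_n$ grows subexponentially, so $\sum_ne^{-\tau|k-n|}X_n$ is finite. Multiplying by $e^{-\tau|k-n|}$, summing and absorbing, we obtain
\[
\|w_k\|_{H^1(\Omega_R)}\leq X_k\leq2\sum_ne^{-\tau|k-n|}Y_n .
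\]
It remains to insert \eqref{shell}, using $\tau'>\tau$ and $\sqrt{n_+}\leq\sqrt{m_+}+\sqrt{|n-m|}$.
\end{proof}

\section{Proofs of Theorems \ref{tres}, \ref{tdec} and \ref{topt}}

\subsection{Sources which do not radiate}

We now use the unboundedness of $c$. Consider a source which is holomorphic in time in the moving frame. We show that if it produces no exterior field in the high harmonics, then it produces none in any harmonic. Products $\xi\cdot x$ are complex bilinear.

\begin{prop}\label{prig}
Let $z\in\R$ and $Q_m=\{\xi\in\C^d:\ \xi\cdot\xi=m+z\}$. Let $g$ be a $2\pi$-periodic holomorphic function on $0<\Ima t<\tau_*$ with values in $L^2(B_R)$, and put
\[
\Gamma_m(\xi)=\frac1{2\pi}\int_{i\tau_0}^{i\tau_0+2\pi}\int_{B_R}e^{ims-i\xi\cdot(y+c(s))}g(s,y)\,dy\,ds .
\]
If $\Gamma_m$ vanishes on $Q_m$ for all $m\geq2$, then it does so for all $m\in\Z$.
\end{prop}

We use Carlson's theorem \cite[\S5.8]{Ti}: a function which is holomorphic and of exponential type in a closed half-plane, and which decays exponentially along the boundary line, vanishes identically.

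\begin{proof}
\emph{Step 1: a generating function.} Let $\mathcal V$ be the set of vectors $\omega=e_1+ie_2$, where $e_1,e_2\in\R^d$ are orthonormal. Since $d\geq3$, it is a connected compact real-analytic manifold, and it spans $\C^d$. We have $\omega\cdot\omega=0$, $\omega\cdot\bar\omega=2$, and $|\omega\cdot y|\leq|y|$ for real $y$. For $r\in\C\setminus\{0\}$, put
\[
\xi_m(r,\omega)=r\omega+\frac{m+z}{4r}\,\bar\omega\ \in Q_m .
\]
Every nonzero point of $Q_m$ is of this form. Indeed, it can be written as $\alpha e_1+i\beta e_2$ with $\alpha,\beta\geq0$ and $\alpha^2-\beta^2=m+z$, and we take $r=(\alpha+\beta)/2$.

Let $R_1=R+2\max_{\Ima t=\tau_0}|c(t)|$. By (A) and the symmetry $c(\bar t)=\overline{c(t)}$, there are $\omega_0\in\mathcal V$ and $t_0$ such that
\begin{equation}\label{big}
\tau_0<\Ima t_0<\tau_*,\qquad|\omega_0\cdot c(t_0)|>R+R_1 .
\end{equation}
Fix $\tau_1\in(\Ima t_0,\tau_*)$, and let $S=\{\tau_0\leq\Ima t\leq\tau_1\}$.

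Take $r_0$ large. For $|r|>r_0$, $\omega\in\mathcal V$, $y\in B_R$, and $t$ in a slightly larger strip than $S$, the contraction principle gives a unique solution $s=t+O(1/|r|)$ of
\[
s=t+\frac{\bar\omega\cdot(y+c(s))}{4r}.
\]
It is holomorphic in $(t,r)$, the difference $s-t$ is $2\pi$-periodic in $t$, and $\partial_ts$ is bounded. With $x=y+c(s)$, we have
\[
ms-\xi_m(r,\omega)\cdot x=mt-r\,\omega\cdot x-\frac{z}{4r}\,\bar\omega\cdot x .
\]
Thus one change of variable, independent of $m$, turns all the numbers $\Gamma_m(\xi_m(r,\omega))$ into the harmonics of the function
\[
\Psi(t,r)=\int_{B_R}\exp\Big(-ir\,\omega\cdot x-\frac{iz}{4r}\,\bar\omega\cdot x\Big)\,g(s,y)\,\partial_ts\,dy .
\]
To justify this, note that on any closed substrip of $0<\Ima s<\tau_*$ the series $\sum_n|g_n(y)|\sup|e^{-ins}|$ converges in $L^2(B_R)$. So $g(\cdot,y)$ is holomorphic and periodic for almost every $y$, with an integrable majorant. Hence $\Psi$ is holomorphic, and Cauchy's theorem, applied for fixed $y$, gives
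\begin{equation}\label{gen}
\Psi(t,r)=\sum_{m\leq1}\Gamma_m(\xi_m(r,\omega))\,e^{-imt},\qquad t\in S,\ |r|>r_0 .
\end{equation}
The terms with $m\geq2$ are absent by hypothesis.

\emph{Step 2: two bounds.} Since $r(c(s)-c(t))$ is bounded, the definition of $\Psi$ gives
\begin{equation}\label{b1}
|\Psi(t,r)|\leq C\exp\big(R|r|+\Ima(r\,\omega\cdot c(t))\big),\qquad t\in S .
\end{equation}
On the line $\Ima t=\tau_0$, the right side is at most $Ce^{R_1|r|}$. By \eqref{gen}, $e^{it}\Psi$ is a power series in $e^{it}$. The maximum principle therefore gives
\begin{equation}\label{b2}
|\Psi(t,r)|\leq Ce^{R_1|r|},\qquad t\in S .
\end{equation}

\emph{Step 3: conclusion.} Let $(t,\omega)$ be close to $(t_0,\omega_0)$, and put $\gamma=\omega\cdot c(t)$. By \eqref{big}, $|\gamma|>R+R_1$. Using \eqref{b1} for one factor and \eqref{b2} for the other, we get
\[
|\Psi(t,r)\Psi(t,-r)|\leq C\exp\big((R+R_1)|r|-|\Ima(\gamma r)|\big).
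\]
This product is of exponential type in the half-plane $\Rea(\gamma r)\geq|\gamma|(r_0+1)$, and it decays exponentially on the boundary. By Carlson's theorem it vanishes. As $\{|r|>r_0\}$ is connected, $\Psi(t,\cdot)=0$.

This holds for an open set of $t$, hence for all $t\in S$. By \eqref{gen}, $\Gamma_m(\xi_m(r,\omega))=0$ for all $m$, all $|r|>r_0$ and all $\omega$ near $\omega_0$. The function $\Gamma_m$ is entire, so this identity extends to all $r\neq0$ and all $\omega\in\mathcal V$. Hence $\Gamma_m=0$ on $Q_m\setminus\{0\}$, and on $Q_m$ by continuity.
\end{proof}

\subsection{Proof of Theorem \ref{tres}}

We return to the notation of Section \ref{s3} and put $\cN=\|M_a\one_{\Omega_R}w\|$.

\begin{prop}\label{pmain}
There are $a,C>0$ such that $\cN\leq C(F+\|f\|)$.
\end{prop}

This implies Theorem \ref{tres}. Indeed, if $f=\one_{\Omega_{R-1}}M_a\tilde f$, then $\|f\|\leq\|\tilde f\|$, and \eqref{flux} gives $F^2\leq\|\tilde f\|\,\cN$. Hence $\cN\leq C\|\tilde f\|$, and $R$ is arbitrary.

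\begin{proof}
\emph{Step 1: reduction to finitely many harmonics.} Let $\cA$ and $A_1$ be the annulus and the exponent given by Proposition \ref{pin} for $\tau=\tau_0$. Apply Lemma \ref{lflux} to this annulus with $B=A_0+A_1+1$, and call $A_2$ the resulting exponent. Set $a=A_1+A_2$.

Convolution with $e^{-\tau_0|n|}$ is bounded on $\ell^2$ with weight $e^{-a\sqrt{n_+}}$. Therefore $\|e^{-a\sqrt{m_+}}W_m\|_{\ell^2}\leq C\cN$, and \eqref{inward} gives
\[
\cN\leq C\|f\|+C\|d_m\|_{\ell^2},\qquad d_m=e^{-A_2\sqrt{m_+}}\|v_m\|_{L^2(\cA)} .
\]
For $m\geq2$ we use Lemma \ref{lflux} with $E=m+\Rea z$, followed by Lemma \ref{lout} on $\cA_0$. For $m\leq0$ we use Lemma \ref{lout} alone. This gives
\[
d_m\leq CF_m+Ce^{-\sqrt m}e^{-a\sqrt m}W_m\quad(m\geq2),\qquad d_m\leq C\langle m\rangle^{-1/2}W_m\quad(m\leq0).
\]
For $J$ large, the terms $W_m$ with $|m|>J$ can be absorbed, and we obtain
\begin{equation}\label{fred}
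\cN\leq C\Big(F+\|f\|+\sum_{|m|\leq J}\|v_m\|_{L^2(\cA)}\Big).
\end{equation}

\emph{Step 2: a limiting solution.} Suppose that the proposition fails for this $a$. Then there are sequences $z^\nu$, $f^\nu$ with $\cN^\nu=1$ and $F^\nu+\|f^\nu\|\to0$. Since $\|w^\nu\|\geq1$, we have $\Ima z^\nu\to0$. We may assume that $z^\nu\to z\in[-1,1]$.

For each bounded open set $\cA'\subset\{|x|>\rho_0\}$, the normalization and Lemma \ref{lout} give
\begin{equation}\label{dom}
\|w_n^\nu\|_{L^2(\Omega_R)}\leq e^{a\sqrt{n_+}},\qquad\|v_m^\nu\|_{L^2(\cA')}\leq C_{\cA'}e^{(A_0+a)\sqrt{m_+}} .
\end{equation}
By elliptic regularity and a diagonal argument, we may assume that $w_n^\nu\rightharpoonup w_n$ in $L^2(\Omega_R)$ for each $n$, and that $v_m^\nu\to v_m$ locally uniformly in $|x|>\rho_0$ for each $m$. By \eqref{fred},
\begin{equation}\label{nonzero}
v_m\neq0\quad\text{for some }m .
\end{equation}

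Let $m\geq2$. In Lemma \ref{lflux}, let first $\nu\to\infty$ and then $B\to\infty$. We find that $v_m=0$ for $|x|>r_1$.

Now let $\tau<\tau_*$ be arbitrary. By \eqref{dom} and dominated convergence, we can pass to the limit in \eqref{inward}. Only the terms with $m\leq1$ survive, so
\[
\|w_k\|_{H^1(\Omega_R)}\leq C_\tau e^{-\tau k_+},\qquad k\in\Z .
\]
Also $\sum_{k\leq0}\|w_k\|^2_{L^2(\Omega_R)}\leq1$. Thus $w=\sum w_ke^{-ikt}$ belongs to $L^2(\T\times\Omega_R)$, and the series defines an $H^1(\Omega_R)$-valued holomorphic function on the whole strip $0<\Ima t<\tau_*$.

\emph{Step 3: contradiction.} Define $g$ and $G$ from this $w$ by \eqref{source}. Then $g$ is holomorphic on the same strip, with values in $L^2(B_R)$. By \eqref{Lh} and \eqref{dom}, we can pass to the limit in \eqref{pair} with $h=R_0(m+z^\nu)\phi$. This gives
\[
v_m=R_0(m+z+i0)G_m\qquad\text{in }|x|>\rho_0 .
\]
Next take $h=e^{-i\xi\cdot x}$ in \eqref{pair}, shift the time integral to $\Ima t=\tau_0$, and integrate by parts in $y$. We find that the Fourier transform $\widehat G_m$ is the function $\Gamma_m$ of Proposition \ref{prig}.

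For $m\geq2$, the distribution $R_0(m+z+i0)G_m$ has compact support, so $\widehat G_m$ vanishes on $Q_m$. By Proposition \ref{prig}, the same is true for every $m$. The polynomial $\xi\cdot\xi-m-z$ is irreducible for $d\geq3$, so $\widehat G_m/(\xi\cdot\xi-m-z)$ is entire.

By the Paley--Wiener division theorem \cite[Theorem 7.3.2]{Hor}, $G_m=(-\Delta-m-z)h_m$ for a distribution $h_m$ supported in the convex hull of $\supp G_m$, hence in $B_{\rho_0}$. Convolving with the fundamental solution gives $R_0(m+z+i0)G_m=h_m$. So $v_m=0$ in $|x|>\rho_0$ for all $m$, which contradicts \eqref{nonzero}.
\end{proof}

\subsection{Proof of Theorem \ref{tdec}}

We use Kato's theory of smooth operators in its local form \cite[Theorems XIII.23, XIII.25, XIII.30]{RS}. Let $Z$ be a bounded operator and $I$ a closed interval, possibly $\R$. If $Z(K-z)^{-1}Z^*$ is uniformly bounded for $\Rea z\in I$ and $0<\Ima z\leq1$, then
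\begin{equation}\label{kato}
\int_\R\|Ze^{-i\sigma K}\one_I(K)\phi\|^2\,d\sigma\leq C\|\phi\|^2,
\end{equation}
and the range of $\one_I(K)Z^*$ lies in the absolutely continuous subspace of $K$.

Take $I=[-1,1]$ and $Z=M_a\one_{\Omega_R}$. As $R$ varies, the ranges of these operators span a dense subspace of $\cH$. Hence $K$ is absolutely continuous on $I$, and on $\R$ by integer shifts. Therefore $U(2\pi)$ is absolutely continuous, and $U(2\pi)^k\rightharpoonup0$ as $k\to\pm\infty$. Since $U(t+2\pi k)=U(t)U(2\pi)^k$, we have $U(t)u_0\rightharpoonup0$. The embedding $L^2(\Omega_R)\subset H^{-s}(\Omega_R)$ is compact, so the convergence is strong in $H^{-s}(\Omega_R)$.

To prove \eqref{log}, put $\tilde u(t)=U(t)u_0$ and $D=i\partial_t$. Let $\gamma\in C_0^\infty((-2,2))$ be equal to $1$ on $[-1,1]$. For an integer $N\geq1$, write
\[
\tilde u=\gamma(D/N)\tilde u+(1-\gamma(D/N))\tilde u=I_1+I_2 .
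\]

\subsubsection{The low energies}
Choose $\beta\in C_0^\infty((-1,1))$ with $\sum_n\beta(\cdot-n)=1$, and put $\psi(t)=\int\beta(\lambda)e^{i\lambda t}d\lambda$. Let $\phi\in\cH$ be the periodization $\sum_k(\psi\tilde u)(t+2\pi k)$. Then $\|\phi\|\leq C\|u_0\|$.

By \eqref{howland}, $e^{-i\sigma K}\phi$ is the periodization of $\psi(\cdot-\sigma)\tilde u$. Its Fourier transform in $\sigma$ is thus supported in $I$, so $\phi=\one_I(K)\phi$. Its $n$-th harmonic is
\[
\frac1{2\pi}\int_\R\psi(t-\sigma)e^{int}\tilde u(t)\,dt=e^{in\sigma}\big(\beta(D-n)\tilde u\big)(\sigma).
\]
So \eqref{kato} gives $\|\beta(D-n)\tilde u\|_{L^2(\R\times\Omega_R)}\leq Ce^{a\sqrt{n_+}}\|u_0\|$. Summing over $|n|\leq2N$ and applying $\gamma(D/N)$, we get
\[
\|I_1\|_{L^2(\R\times\Omega_R)}\leq CNe^{a\sqrt{2N}}\|u_0\| .
\]

\subsubsection{The high energies}
Let $k\geq1$ be an integer. Differentiating the equation in time shows that $D^k\tilde u$ is bounded by $C_k\|u_0\|$ in $L^\infty(\R;H^{-2k}(\Omega_R))$. The function $(1-\gamma(\lambda))\lambda^{-k}$ is the Fourier transform of an integrable function. Hence
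\[
\|I_2\|_{L^\infty(\R;H^{-2k}(\Omega_R))}\leq C_kN^{-k}\|u_0\| .
\]

For $s=2k$, the left side of \eqref{log} is therefore at most
\[
C\big(T^{-1/2}Ne^{a\sqrt{2N}}+N^{-k}\big)\|u_0\|.
\]
The choice $N=\lceil(\log T)^2/(8a)^2\rceil$ proves \eqref{log} for $s=2k$. The other values of $s$ follow by interpolation with the conservation of the $L^2$ norm and H\"older's inequality in time. \qed

\subsection{Proof of Theorem \ref{topt}}

We use the gauge transformation
\begin{equation}\label{gauge}
e^{-i\dot c\cdot y/2}\,K\,e^{i\dot c\cdot y/2}=-i\partial_t-\Delta+V,\qquad V=\tfrac12\,\ddot c\cdot y-\tfrac14\,\dot c\cdot\dot c .
\end{equation}
Under the present hypothesis, $V$ is invariant under rotations of $(y_1,y_2)$. Below, $\|\cdot\|_\infty$ is the supremum norm over $y\in B_1$.

Let $P_\ell$ be the Dirichlet Laplacian of $B_1$, restricted to functions of angular momentum $\ell\gg1$ in the plane $(y_1,y_2)$. Its eigenvalues are the squared Bessel zeros $j_{\ell'+d/2-1,k}^2$, with $\ell'\geq\ell$ and $k\geq1$. The lowest is $\lambda_\ell=(1+o(1))\ell^2$, and all the others are at least $\lambda_\ell+\ell$. Indeed, increasing $\ell'$ increases the centrifugal potential by at least $2\ell$, and consecutive zeros differ by at least $\pi$.

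Let $\Pi$ be the projection onto the harmonics $|n|\leq\ell/2$. On its range, $\Pi(-i\partial_t+P_\ell+V)\Pi$ is self-adjoint with compact resolvent. It has an eigenvalue $\lambda$ with $|\lambda-\lambda_\ell|\leq\|V\|_\infty$. Let $p$ be a normalized eigenfunction. By the spectral gap,
\[
(|n|-\|V\|_\infty)\|p_n\|\leq\sum_j\|V_j\|_\infty\|p_{n-j}\|,\qquad|n|\leq\ell/2 .
\]
Since $\sum e^{\tau_0|j|}\|V_j\|_\infty<\infty$, we may multiply by $e^{\tau_0|n|}$, sum over $|n|$ larger than a fixed constant, and absorb. This gives $\sum e^{\tau_0|n|}\|p_n\|\leq C$, uniformly in $\ell$. Hence $\|(1-\Pi)Vp\|\leq Ce^{-\tau_0\ell/2}$.

Next we prove an Agmon estimate. Put $\varphi=(\frac12-\varrho)_+$ and pair the eigenvalue equation with $e^{2\ell\varphi}p$. For large $\ell$ we get
\[
\ell^2\|\varrho^{-1}e^{\ell\varphi}p\|^2\leq\|\nabla(e^{\ell\varphi}p)\|^2\leq3\ell^2\|e^{\ell\varphi}p\|^2 .
\]
As $\varrho^{-2}\geq4$ where $\varphi\neq0$, it follows that $\|e^{\ell\varphi}p\|\leq2$. So $p=O(\ell e^{-\ell/4})$ in $L^2(\T;H^1(B_1\cap\{\varrho<1/4\}))$.

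Let $\chi(\varrho)$ be smooth, equal to $0$ for $\varrho\leq1/8$ and to $1$ for $\varrho\geq1/4$. Extended by zero, the function $q=e^{-i\lambda t}e^{i\dot c\cdot y/2}\chi p$ takes values in $D(P)$. It solves $i\partial_tq=H(t)q$ up to an error which is $O(e^{-\delta\ell})$ in $L^2$ on each period, for some $\delta>0$. By Duhamel's formula,
\[
\|U(t)q(0)-q(t)\|\leq C(1+t)e^{-\delta\ell},\qquad t\geq0 .
\]
On each period, $q$ has norm $1+o(1)$ in $L^2_tL^2$ and norm $O(\ell)$ in $L^2_tH^1$. Hence $\|q(0)\|=1+o(1)$. By interpolation, the norm of $q$ in $L^2_tH^{-s}(B_1)$ on each period is at least $\ell^{-s}/C$. The choice $\ell=\lceil2\delta^{-1}\log T\rceil$ completes the proof. \qed

\section{The case of weak trapping. Proof of Theorem \ref{tweak}}

\subsection{Removing the loss}

We keep the notation of Section \ref{s3} and put $\cW=\|\one_{\Omega_R}w\|$. Let $L$ be the constant of Lemma \ref{lflux} for $B=A_0+1$, and let $\rho_*=2L+\max_\R|c|$.

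\begin{prop}\label{pweak}
Assume {\rm(A)} and {\rm(W)}. For every $\rho\geq R$ and every $\chi_1\in C_0^\infty(\{|y|>\rho_*\})$,
\[
\|\one_{\Omega_\rho}w\|+\|\chi_1w\|_{L^2(\T;H^{1/2})}\leq C\|f\| .
\]
This holds uniformly for $\Rea z\in\R$ and $0<\Ima z\leq1$.
\end{prop}

\begin{proof}
Multiplication by $e^{ikt}$ preserves these norms, so we may assume $|\Rea z|\leq1$.

\emph{Step 1: exterior bounds.} We have $\|G\|_{L^2(\T;H^{-1})}\leq C\cW$. The free resolvent bound then gives
\begin{equation}\label{w1}
\|\one_{\Omega_\rho}w\|\leq C_\rho\cW .
\end{equation}
Let $\cA\subset\{|x|>2L\}$ be a bounded annulus. Lemmas \ref{lout} and \ref{lflux} give
\[
\|v_m\|_{L^2(\cA)}\leq C\big(m^{-1/4}F_m+e^{-\sqrt m}W_m\big)\quad(m\geq2),\qquad\|v_m\|_{L^2(\cA)}\leq CW_m\quad(m\leq1).
\]
For $\chi\in C_0^\infty(\cA)$, Caccioppoli's inequality and interpolation give
\[
\|\chi v_m\|_{H^{1/2}}\leq C(1+m_+)^{1/4}\|v_m\|_{L^2(\cA)}.
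\]
Sum the squares, use $\|W_m\|_{\ell^2}\leq C\cW$, and return to the moving frame. We obtain
\begin{equation}\label{w2}
\|\chi_1w\|_{L^2(\T;H^{1/2})}\leq C(F+\cW).
\end{equation}

\emph{Step 2: the obstacle at rest.} Let $h\in L^2(\Omega_R)$ have norm one, and let $u=(P-n-z)^{-1}h$. By (W), both $\|u\|_{L^2(\cA_0)}$ and $\Ima z\,\|u\|^2=|\Ima\langle h,u\rangle|$ tend to zero as $n\to+\infty$, uniformly in $h$ and $z$. Lemma \ref{lflux} and Caccioppoli's inequality show that $\|\chi_1u\|_{H^{1/2}}\to0$ uniformly. By transposition,
\begin{equation}\label{w3}
\|\one_{\Omega_R}(P-n-z)^{-1}\chi_1\|_{H^{-1/2}\to L^2}\longrightarrow0\qquad(n\to+\infty).
\end{equation}

\emph{Step 3: gluing.} Let $\chi\in C_0^\infty(\R^d)$ be equal to $1$ near $\overline B_{\rho_*}$. Put $p=e^{-i\dot c\cdot y/2}w$ and $q=\chi p$. By \eqref{gauge},
\[
(P-n-z)q_n=\big(e^{-i\dot c\cdot y/2}f-Vq-[\Delta,\chi]p\big)_n .
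\]
By \eqref{w1}, the first two terms in the bracket have norm at most $C(\|f\|+\cW)$ in $\cH$. The third is supported in $|y|>\rho_*$, and by \eqref{w2} its norm in $L^2(\T;H^{-1/2})$ is at most $C(F+\cW)$. By (W) and \eqref{w3}, we can fix $N$ so large that
\[
\Big(\sum_{n>N}\|q_n\|^2_{L^2(\Omega_R)}\Big)^{1/2}\leq\tfrac12\big(\|f\|+F+\cW\big).
\]
The harmonics of $e^{-i\dot c\cdot y/2}$ are $O(e^{-\tau_0|j|})$ on $B_R$, so $\|q_n\|_{L^2(\Omega_R)}\leq CW_n$. The harmonics $n\leq N$ therefore contribute at most $C_N\cN$.

Since $\|\one_{\Omega_R}q\|=\cW$, Proposition \ref{pmain} gives $\cW\leq C(F+\|f\|)$. By \eqref{flux}, $F^2\leq\cW\|f\|$. Hence $F+\cW\leq C\|f\|$, and we conclude with \eqref{w1} and \eqref{w2}.
\end{proof}

We can now apply \eqref{kato} with $I=\R$ and $Z=\one_{\Omega_{R-1}}$. Taking $\phi(t)=U(t)u_0$ for $0\leq t<2\pi$ gives \eqref{ile}, since $R$ is arbitrary.

\subsection{Scattering}

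We treat $t\to+\infty$. The other limit follows by time reversal, because $c(-t)$ also satisfies (A). The data $u_0$ for which $u_+$ exists form a closed subspace $\mathcal S$ of $L^2(\Omega)$, on which $u_0\mapsto u_+$ is an isometry.

Let $f\in\cH$ have bounded spatial support, and choose $R$ accordingly. Put $\phi=(K-i)^{-1}f$. Such vectors $\phi$ are dense in $\cH$. Let $\chi\in C_0^\infty(\R^d)$ be equal to $1$ near the closed ball of radius $\rho_*+\max_\R|c|$. Choose $\rho$ and $\chi_1$ as in Proposition \ref{pweak} so that, for all $t$, $\supp\chi-c(t)\subset B_\rho$ and $\chi_1=1$ near $\supp\nabla\chi-c(t)$. Write
\[
\|h\|_*^2=\|h\|^2_{L^2(\Omega_\rho)}+\|\chi_1h\|^2_{H^{1/2}} .
\]
By the resolvent identity and Proposition \ref{pweak},
\[
\int_\T\|((K-z)^{-1}\phi)(t)\|_*^2\leq C|z-i|^{-2}\|f\|^2,\qquad0<\Ima z\leq\tfrac12 .
\]
Integrate in $\Rea z$, apply Plancherel's theorem, and let $\Ima z\to0$. With \eqref{howland}, this gives
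\[
\int_0^{2\pi}\int_{t_0}^\infty\|U(t,t_0)\phi(t_0)\|_*^2\,dt\,dt_0<\infty .
\]

Fix $t_0$ for which the inner integral is finite, and let $u$ solve \eqref{schrod} with $u_0=U(t_0)^{-1}\phi(t_0)$. Then
\[
(i\partial_t+\Delta)\big((1-\chi)u\big)=-[\Delta,\chi]u\in L^2((t_0,\infty);H^{-1/2}(\R^d)),
\]
and the right side has fixed compact support in $x$. For such sources $h$, the dual of the free local smoothing estimate \cite{BK} states that
\[
\Big\|\int e^{-it\Delta}h(t)\,dt\Big\|_{L^2}\leq C\|h\|_{L^2H^{-1/2}} .
\]
Hence $(1-\chi)u(t)-e^{it\Delta}u_+\to0$ in $L^2$ for some $u_+$.

The mass of $u(t)$ on $\supp\chi$ is integrable in time, so it tends to zero along a sequence. Therefore $\|u_+\|=\|u_0\|$. Free solutions decay locally, so the mass of $u(t)$ outside $\supp\chi$ tends to $\|u_+\|^2=\|u_0\|^2$. It follows that $\chi u(t)\to0$, and $u_0\in\mathcal S$.

If $b\perp\mathcal S$, the function $U(t)b$, $0\leq t<2\pi$, is thus orthogonal in $\cH$ to all these vectors $\phi$. So $b=0$, and $\mathcal S=L^2(\Omega)$.

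Finally, let $u_+$ be a Schwartz function. Then $(1-\chi)e^{it\Delta}u_+$ satisfies the boundary condition in \eqref{schrod}, and it solves the equation up to an error $O(\langle t\rangle^{-d/2})$ in $L^2$. This error is integrable in time. By Cook's argument, $u_+$ is the asymptotic state of some solution. The isometry $u_0\mapsto u_+$ has dense range, and is therefore unitary. \qed

\end{document}
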